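\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\scriptP}{\mathcal{P}}
\newcommand{\scriptR}{\mathcal{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Optimal curvature weights for Fourier extension]{Optimal curvature weights for Fourier extension from smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which powers of the Gaussian curvature restore Fourier extension estimates for all smooth hypersurfaces in $\R^{d+1}$. We do so for bounded densities throughout the open Tomas--Stein range $q>2+4/d$, and for $L^2$ densities when $q>2+8/d$. We also show that any power larger than twice the affine one suffices for the Tomas--Stein inequality itself.
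\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the extension operator
$$
\E_\phi g(x,t):=\int e^{i(x\cdot\xi+t\phi(\xi))}g(\xi)\,d\xi,\qquad (x,t)\in\R^d\times\R,
$$
where $\phi$ is a smooth real function on an open set $U\subseteq\R^d$. On compact sets where $H_\phi:=|\det D^2\phi|$ has no zeros, the Tomas--Stein theorem \cite{Tomas} bounds $\E_\phi$ from $L^2$ to $L^q$ for $q\geq 2+\frac4d$. Once $H_\phi$ vanishes, the admissible exponents depend delicately on $\phi$ (see \cite{IM} for $d=2$), and there may be no finite ones. The standard remedy is to insert a power of the curvature. This leads to the following question: for which $\beta$ does
\begin{equation}\label{E:main}
\|\E_\phi(H_\phi^\beta\, a\, g)\|_{L^q(\R^{d+1})}\leq C\|g\|_{L^s(\R^d)}
\end{equation}
hold for \emph{every} smooth $\phi$ and every continuous cutoff $a$? Extension with respect to affine surface measure, $H_\phi^{1/(d+2)}d\xi$, is the case $\beta=\frac1{(d+2)s'}$.

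For plane curves, Sj\"olin \cite{Sjolin} showed that the answer is $\beta>\frac1q$. For $d=2$, after work on special classes of surfaces (for instance \cite{CKZ}), Li \cite{Li} obtained the sharp $L^2$ estimates for all smooth surfaces, using the decoupling theorem of Li--Yang \cite{LY}. Much less is known when $d\geq3$. The damped decay estimate of Sogge--Stein \cite{SS} applies to every $\phi$, but the resulting $\beta$ does not tend to zero with the dimension. Oberlin's uniform theorem \cite{Oberlin} assumes a multiplicity bound and does not go below $q=4$. Stronger results exist for certain hypersurfaces of revolution \cite{BSrot}. We know of no earlier estimate with affine surface measure and $q<4$ that is valid for all smooth, or even all polynomial, $\phi$.

We show that, in every dimension, the answer is $\beta>\frac1{qd}$ in a range of exponents that includes $s=\infty$, $q>2+\frac4d$ and $s=2$, $q>2+\frac8d$. For $s=2$ and $2+\frac4d\leq q\leq2+\frac8d$ we come within a factor of two of the necessary power. In particular, we do not prove the conjectured affine Tomas--Stein inequality.

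Our strategy is borrowed from Stovall's treatment of weighted averages on curves \cite{BS}. One freezes the size of the weight, and localizes to balls whose radius is a tiny power of the relevant small parameter. On such balls a Taylor polynomial of high degree is as good as the original function. It remains to prove estimates that depend only on the degree, and here, as in \cite{BS}, uniformity comes from rescaling and compactness.

\subsection{A motivating example}

Let $\phi(\xi)=(|\xi|-1)^2$ near the unit sphere. On the shell $|\xi|-1\sim\rho$ we have $H_\phi\sim\sigma:=\rho^{d-1}$. Let $\chi$ be a nonnegative cutoff to this shell. Stationary phase suggests that $|\E_\phi\chi|\lesssim|t|^{-d/2}\sigma^{-1/2}$, and this bound would give the affine Tomas--Stein inequality on the shell. However, if $x=0$ and $t$ is a small multiple of $\rho^{-2}$, there is no oscillation, and
$$
|\E_\phi\chi(0,t)|\sim\rho\sim|t|^{-d/2}\sigma^{-1}.
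$$
Obstructions of this kind to decay with affine weights are well known; cf.\ \cite{CDMM,CZ}.

The example suggests two arguments. First, $\sigma^{-1}$ is in fact the worst possible loss, provided the cutoff is allowed to depend on $t$. This gives the Tomas--Stein inequality with twice the affine power. Second, the trouble is confined to a neighborhood of a variety, here the sphere, and one can use the curvature of that variety to cut the neighborhood into small convex pieces. Rescaling the pieces and repeating gives the sharp power. For surfaces in $\R^3$, decoupling along the zero set of the Hessian determinant and then rescaling is the method of \cite{LY,Li}.

\section{Basic notions and statements of the main results}

\subsection*{Notation}
We fix $d\geq2$. The relation $A\lesssim B$ means $A\leq CB$; each section specifies what $C$ may depend on. We set
$$
q_0:=2+\tfrac4d,\qquad \scriptR:=\{(s,q):1<s\leq\infty,\ q_0<q<\infty,\ q>\tfrac{d+4}d\,s'\}.
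$$
Thus $(q,q)$ and $(\infty,q)$ lie in $\scriptR$ for every finite $q>q_0$, and $(2,q)$ does for every finite $q>2+\frac8d$.

The closed ball of radius $r$ about $0\in\R^d$ is $\B_r$. Using operator norms for derivatives, we write
$$
\|f\|_*:=\max_{0\leq j\leq d+1}\sup_{\B_2}|D^jf|.
$$
Let $\scriptP_D$ be the space of real polynomials of degree at most $D$, where $D\geq2$. For $0\leq\tau\leq1$, let $\F_D(\tau)$ be the set of real $\phi\in C^{d+1}(\B_2)$ such that $\|\phi-P\|_*\leq\tau$ for some $P\in\scriptP_D$ with $\|P\|_*\leq1$. Finally,
$$
\Omega_\sigma(\phi):=\{\xi\in\B_1:H_\phi(\xi)\geq\sigma\}.
$$
A function is said to be supported in a set if it vanishes outside of that set.

\subsection*{Results}
Let $\phi\in C^\infty(U)$ be real, and let $a$ be continuous with compact support in $U$. No finite type, convexity or multiplicity condition is imposed.

\begin{theorem}\label{T:main}
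If $(s,q)\in\scriptR$ and $\beta>\frac1{qd}$, then \eqref{E:main} holds, with $C$ depending on $\phi,a,s,q,\beta$.
\end{theorem}

\begin{theorem}\label{T:L2}
If $s=2$, $q_0\leq q<\infty$, and
$$
\beta>\max\bigl\{\tfrac1{qd},\ \tfrac{d+6}{2qd}-\tfrac14\bigr\},
$$
then \eqref{E:main} holds. In particular, the Tomas--Stein inequality $(s,q)=(2,q_0)$ holds for every $\beta>\frac1{d+2}$.
\end{theorem}

The affine power at $(2,q_0)$ is $\frac1{q_0d}=\frac1{2(d+2)}$. The condition on $\beta$ in Theorem~\ref{T:main} cannot be weakened, even to include the endpoint.

\begin{proposition}\label{P:optimality}
There exist $\phi$ and $a$ as above for which \eqref{E:main} fails whenever $1\leq s\leq\infty$, $1\leq q<\infty$, and $0\leq\beta\leq\frac1{qd}$.
\end{proposition}

For polynomials the endpoint does hold, with no dependence on the coefficients.

\begin{theorem}\label{T:poly}
If $(s,q)\in\scriptR$, $P\in\scriptP_D$, and $g$ is supported in $\B_1$, then
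$$
\|\E_P(H_P^{1/(qd)}g)\|_q\leq C(d,D,s,q)\|g\|_s.
$$
\end{theorem}

All three theorems will be deduced from two estimates on the sets $\Omega_\sigma(\phi)$.

\begin{proposition}\label{P:L2}
For each $D$ there exists $c=c(d,D)>0$ with the following property. If $0<\sigma\leq1$, $\phi\in\F_D(c\sigma^2)$, and $g$ is supported in $\Omega_\sigma(\phi)$, then for every $\eps>0$,
$$
\|\E_\phi g\|_{q_0}\leq C(d,D,\eps)\,\sigma^{-\frac1{d+2}-\eps}\|g\|_2.
$$
\end{proposition}

\begin{proposition}\label{P:Lq}
Let $q_0<q\leq\frac{2(d+1)}{d-1}$. There exists $L=L(d,q)\geq2$, and for each $D$ there exists $c=c(d,D,q)>0$, with the following property. If $0<\sigma\leq1$, $\phi\in\F_D(c\sigma^L)$, and $g$ is supported in $\Omega_\sigma(\phi)$, then
$$
\|\E_\phi g\|_q\leq C(d,D,q)\,\sigma^{-\frac1{qd}}\|g\|_q.
$$
\end{proposition}

That $L$ does not depend on $D$ is what allows us to pass to smooth functions.

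\subsection*{Examples}
\emph{Affine surface measure.} Let $d\nu=H_\phi^{1/(d+2)}d\xi$. Apply the theorems to $g=fH_\phi^{1/((d+2)s)}$, with $\beta=\frac1{(d+2)s'}$. Arithmetic gives the following.

\begin{corollary}
The estimate $\|\E_\phi(H_\phi^{1/(d+2)}af)\|_q\leq C\|f\|_{L^s(\nu)}$ holds for all $(s,q)\in\scriptR$. It also holds for $s=2$ and $q>\frac{2(d+2)(d+6)}{d(d+4)}$.
\end{corollary}

Locally, $H_\phi$ is comparable to the absolute value of the Gaussian curvature. Hence the corollary and Theorems~\ref{T:main} and~\ref{T:L2} apply to every compact smooth hypersurface.

\emph{Polynomial dispersion.} By Theorem~\ref{T:poly} and Plancherel's theorem, if $P\in\scriptP_D$, $2+\frac8d<q<\infty$, and $\widehat u$ is supported in $\B_1$, then
$$
\|e^{itP(-i\nabla)}H_P(-i\nabla)^{1/(qd)}u\|_{L^q(\R^{d+1})}\leq C(d,D,q)\|u\|_2.
$$

\subsection*{Outline}
Section~\ref{S:invariants} records how the weight transforms. Proposition~\ref{P:L2} is proved in Section~\ref{S:L2}. Proposition~\ref{P:Lq} is proved in Section~\ref{S:Lq}, apart from a compactness statement that is deferred to the appendix. Section~\ref{S:optimality} contains the counterexample, and Section~\ref{S:main} the proofs of the theorems.

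\section{Invariants of the weight}\label{S:invariants}

Let $T(\xi)=\xi_0+A\xi$ be an invertible affine map, and write $|T|:=|\det A|$. Given $h>0$ and an affine function $\ell$, define
\begin{equation}\label{E:tilde}
\tilde\phi:=h^{-1}(\phi\circ T-\ell),\qquad \tilde g:=g\circ T,\qquad \tilde\sigma:=h^{-d}|T|^2\sigma.
\end{equation}

\begin{proposition}\label{P:scaling}
We have $H_{\tilde\phi}\geq\tilde\sigma$ exactly where $H_\phi\circ T\geq\sigma$, and
\begin{equation}\label{E:scaling}
\|\E_\phi g\|_q=|T|^{1-\frac1q}h^{-\frac1q}\|\E_{\tilde\phi}\tilde g\|_q.
\end{equation}
Consequently, $\|\E_{\tilde\phi}\tilde g\|_q\leq C\tilde\sigma^{-\frac1{qd}}\|\tilde g\|_s$ if and only if
\begin{equation}\label{E:scaling2}
\|\E_\phi g\|_q\leq C|T|^{1-\frac1q-\frac1s-\frac2{qd}}\sigma^{-\frac1{qd}}\|g\|_s.
\end{equation}
\end{proposition}

\begin{proof}
By the chain rule, $H_{\tilde\phi}=h^{-d}|T|^2H_\phi\circ T$. By a change of variables,
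$$
|\E_\phi g(x,t)|=|T|\,|\E_{\tilde\phi}\tilde g(A^{\top}x+t\nabla\ell,ht)|,\qquad \|\tilde g\|_s=|T|^{-1/s}\|g\|_s.
$$
The assertions follow.
\end{proof}

Thus $\frac1{qd}$ is the power of $\sigma$ for which $h$ drops out. We call $T$ \emph{admissible} if $T(\B_2)\subseteq\B_2$. Compositions of admissible maps are admissible. An admissible map has $\|A\|\leq1$, so $|T|\leq1$ and $\|f\circ T\|_*\leq\|f\|_*$.

\section{Cutoffs that vary with time: The proof of Proposition~\ref{P:L2}}\label{S:L2}

In this section, constants depend only on $d$ and $D$ unless a subscript indicates otherwise. Let $\|\phi-P\|_*\leq\tau\leq c\sigma^2$, with $P\in\scriptP_D$, $\|P\|_*\leq1$, and $c$ small. Then $\|\phi\|_*\leq2$ and $|H_\phi-H_P|\lesssim\tau$ on $\B_2$. We write $\Omega:=\Omega_\sigma(\phi)$, which we may assume is nonempty, and
$$
\Omega^\rho:=\{\xi:\dist(\xi,\Omega)\leq\rho\}.
$$

By Remez's inequality, there exists $c_1\in(0,\frac14]$ such that every polynomial $p$ of degree at most $dD$ satisfies $|p|\geq4c_1\sup_B|p|$ on at least half of any ball $B$. We apply this to $\det D^2P$, whose modulus is at least $\sigma/2$ on $\Omega$. For $c$ small, it follows that
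\begin{equation}\label{E:remez}
|B\cap\{H_\phi\geq c_1\sigma\}|\geq\tfrac12|B|\quad\text{for each ball $B\subseteq\B_2$ centered in $\Omega$.}
\end{equation}

\begin{lemma}\label{L:mult}
The map $\nabla\phi$ is at most $D^d$-to-one on $G:=\B_{3/2}\cap\{H_\phi\geq c_1\sigma\}$.
\end{lemma}

\begin{proof}
Suppose that $\xi_1,\ldots,\xi_n\in G$ are distinct and $\nabla\phi(\xi_i)=v$. The matrices $S_i:=D^2\phi(\xi_i)$ satisfy $\|S_i^{-1}\|\leq M:=2^{d-1}/(c_1\sigma)$. Put $r:=1/(8M)$, and take $c$ so small that $\tau\leq1/(48M^2)$.

On $B(\xi_i,r)$, both $D^2\phi$ and $D^2P$ are within $1/(2M)$ of $S_i$. Hence $\nabla\phi$ is injective on this ball, so the $\xi_i$ are $r$-separated. Moreover, the map
$$
\xi\mapsto\xi-S_i^{-1}(\nabla P(\xi)-v)
$$
is a $\frac12$-contraction there, and it moves $\xi_i$ by at most $M\tau\leq r/6$. It therefore has a fixed point within $r/3$ of $\xi_i$. These fixed points are $n$ distinct nondegenerate zeros of $\nabla P-v$, and B\'ezout's theorem gives $n\leq D^d$.
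\end{proof}

Fix $c_2\in(0,\frac1{16}]$ so small that $H_\phi\geq\sigma/2$ on $\Omega^{3c_2\sigma}$. This is possible because $H_\phi$ is Lipschitz.

\begin{lemma}\label{L:measure}
Let $0<\rho\leq\frac18$, $r>0$, and $v\in\R^d$. If $r\geq\rho$, or if $\rho\leq c_2\sigma$, then
$$
|\{\xi\in\Omega^{3\rho}:|\nabla\phi(\xi)-v|\leq r\}|\lesssim r^d\sigma^{-1}.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{L:mult} and the area formula,
\begin{equation}\label{E:area}
|\{\xi\in G:|\nabla\phi(\xi)-v|\leq r\}|\lesssim r^d\sigma^{-1},\qquad r>0.
\end{equation}
If $\rho\leq c_2\sigma$, then $\Omega^{3\rho}\subseteq G$ and we are done.

Suppose that $r\geq\rho$, and let $Y$ be the set in the lemma. Among the points of $\Omega$ within $3\rho$ of $Y$, choose a maximal $\rho$-separated collection $\{\xi_i\}$. The balls $B(\xi_i,4\rho)$ cover $Y$. The balls $B(\xi_i,\rho/2)$ are disjoint, and $|\nabla\phi-v|\lesssim r$ on them. By \eqref{E:remez}, half of each of the latter lies in $G$. Now apply \eqref{E:area}.
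\end{proof}

For $0<\rho\leq\frac18$, choose a smooth $\chi_\rho$ with $1_{\Omega^\rho}\leq\chi_\rho\leq1_{\Omega^{2\rho}}$ and $|D^j\chi_\rho|\lesssim_j\rho^{-j}$. Define
$$
K_t^\rho(x):=\E_\phi\chi_\rho(x,t).
$$

\begin{lemma}\label{L:kernel}
For $\Lambda\geq1$,
\begin{align}
\|K_t^\rho\|_\infty&\lesssim\Lambda^{2d}\rho^d\sigma^{-1}&&\text{if }(\Lambda\rho)^{-2}\leq|t|\leq\rho^{-2},\label{E:K1}\\
\|K_t^\rho\|_\infty&\lesssim|t|^{-d/2}\sigma^{-1}&&\text{if }\rho\leq c_2\sigma\text{ and }|t|\geq(2\rho)^{-2}.\label{E:K2}
\end{align}
\end{lemma}

\begin{proof}
Let $\lambda:=\min\{\rho,|t|^{-1/2}\}$. Decompose $\chi_\rho$ using a partition of unity adapted to boundedly overlapping balls of radius $\lambda/2$. The balls that matter lie in $\Omega^{3\rho}$. On each of them, $t\phi$ differs from its first order Taylor polynomial by a function whose $j$-th derivatives are $O(\lambda^{-j})$, $j\leq d+1$. We treat the exponential of this function as part of the amplitude and integrate by parts $d+1$ times. Since $\lambda t\nabla\phi$ varies by $O(1)$ on each ball, summing gives
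$$
|K_t^\rho(x)|\lesssim\int_{\Omega^{3\rho}}\bigl(1+r^{-1}|\nabla\phi(\xi)+x/t|\bigr)^{-d-1}d\xi,\qquad r:=(\lambda|t|)^{-1}.
$$
In the first case $\rho\leq r\leq\Lambda^2\rho$, and in the second $r\leq2|t|^{-1/2}$. In either case Lemma~\ref{L:measure}, applied with radii $2^nr$, $n\geq0$, bounds the integral by $Cr^d\sigma^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:L2}]
Write $q=q_0$ and $\theta:=1-\frac2q=\frac2{d+2}$, and note that $\frac{d\theta}2=\frac2q$. By duality it suffices to show that
\begin{equation}\label{E:dual}
\int_\Omega|\E_\phi^*F|^2\lesssim_\eps\sigma^{-\theta-\eps}\|F\|_{q'}^2
\end{equation}
for bounded, compactly supported $F$. Convolution with $K_t^\rho$ is bounded on $L^2(\R^d)$, uniformly in $t$ and $\rho$. By interpolation,
\begin{equation}\label{E:TT}
\Bigl|\int\chi_\rho\,\E_\phi^*F_1\,\overline{\E_\phi^*F_2}\Bigr|\lesssim\iint\|K^\rho_{t-t'}\|_\infty^\theta\|F_1(\cdot,t')\|_{q'}\|F_2(\cdot,t)\|_{q'}\,dt\,dt'.
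\end{equation}

Let $\alpha(\rho)$ be the least constant such that $\int_{\Omega^\rho}|\E_\phi^*F|^2\leq\alpha(\rho)\|F\|_{q'}^2$ whenever $F$ is supported in a time interval of length $\rho^{-2}$. Fix an integer $\Lambda\geq2$. Since $\|K_t^\rho\|_\infty\lesssim1$, \eqref{E:TT} gives $\alpha(\rho)\lesssim_\Lambda1$ for $\frac1{8\Lambda}\leq\rho\leq\frac18$.

Suppose that $\rho\leq\frac1{8\Lambda}$. Split $F=\sum F_i$ according to $\Lambda^2$ consecutive time intervals of length $(\Lambda\rho)^{-2}$, and expand $\int\chi_\rho|\sum_i\E_\phi^*F_i|^2$. Because $\supp\chi_\rho\subseteq\Omega^{\Lambda\rho}$ and $q'\leq2$, the terms with $|i-j|\leq1$ contribute at most
$$
3\sum_i\int\chi_\rho|\E_\phi^*F_i|^2\leq3\alpha(\Lambda\rho)\sum_i\|F_i\|_{q'}^2\leq3\alpha(\Lambda\rho)\|F\|_{q'}^2.
$$
By \eqref{E:TT}, \eqref{E:K1}, and H\"older's inequality in time, the other terms contribute at most
$$
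C_\Lambda(\rho^d\sigma^{-1})^\theta\rho^{-4/q}\|F\|_{q'}^2=C_\Lambda\sigma^{-\theta}\|F\|_{q'}^2.
$$
Thus $\alpha(\rho)\leq3\alpha(\Lambda\rho)+C_\Lambda\sigma^{-\theta}$. Choosing $\Lambda$ with $\Lambda^\eps\geq3$ and iterating, we obtain
$$
\alpha(\rho)\lesssim_\eps\rho^{-\eps}\sigma^{-\theta},\qquad 0<\rho\leq\tfrac18.
$$

Finally, let $\rho=c_2\sigma$. Split a general $F$ according to time intervals of length $(2\rho)^{-2}$, and expand as before. The terms with $|i-j|\leq1$ contribute at most $3\alpha(2\rho)\|F\|_{q'}^2$. By \eqref{E:TT} and \eqref{E:K2}, the rest contribute at most
$$
C\sigma^{-\theta}\iint|t-t'|^{-2/q}\|F(\cdot,t')\|_{q'}\|F(\cdot,t)\|_{q'}\,dt\,dt'\lesssim\sigma^{-\theta}\|F\|_{q'}^2,
$$
by the Hardy--Littlewood--Sobolev inequality. This proves \eqref{E:dual}.
\end{proof}

\section{Rescaling ellipsoids: The proof of Proposition~\ref{P:Lq}}\label{S:Lq}

Fix $q_0<q\leq\frac{2(d+1)}{d-1}$. Constants in this section depend only on $d,D,q$. Define
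\begin{equation}\label{E:exponents}
\kappa:=1-\tfrac2q-\tfrac2{qd},\qquad \eta:=\tfrac13\bigl(\kappa-\tfrac12+\tfrac1q\bigr),\qquad \mu:=\kappa-\eta.
\end{equation}
Here $\kappa$ is the exponent of $|T|$ in \eqref{E:scaling2} when $s=q$. The hypothesis $q>q_0$ says precisely that $\eta>0$, and we have $\mu-\eta=\frac12-\frac1q+\eta$.

We call $P\in\scriptP_D$ \emph{normalized} if $P(0)=0$, $\nabla P(0)=0$, and $\|P\|_*=1$. The following proposition is proved in the appendix.

\begin{proposition}\label{P:step}
There exist $\tau_0,c_0\in(0,1]$ with the following property. If $\|\phi-P\|_*\leq\tau_0$ for some normalized $P$, then there are a finite Borel partition $S_0,\ldots,S_n$ of $\B_1$ and admissible maps $T_1,\ldots,T_n$ such that\\
(i) $H_\phi\geq c_0$ on $S_0$, and $S_j\subseteq T_j(\B_1)$ for $j\geq1$;\\
(ii) whenever $g_j\in L^1$ is supported in $S_j$ and $\E_\phi g_j\in L^q$, $1\leq j\leq n$,
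\begin{equation}\label{E:step}
\Bigl\|\sum_{j\geq1}\E_\phi g_j\Bigr\|_q\leq\frac12\Bigl(\sum_{j\geq1}|T_j|^{-\mu q}\|\E_\phi g_j\|_q^q\Bigr)^{1/q}.
\end{equation}
\end{proposition}

After decreasing $\tau_0$, we may apply Proposition~\ref{P:L2} to such $\phi$ with $\sigma=c_0$. Together with the trivial $L^\infty$ bound and H\"older's inequality, this gives
\begin{equation}\label{E:nondeg}
\|\E_\phi g_0\|_q\lesssim\|g_0\|_q\quad\text{for $g_0$ supported in $S_0$.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{P:Lq}]
Let $L:=1+2/\eta$. Suppose that $\|\phi-P\|_*\leq c\sigma^L$, where $P\in\scriptP_D$, $\|P\|_*\leq1$, and $c$ is small. For admissible $T$, let $N(T)$ be the least constant such that $\|\E_\phi g\|_q\leq N(T)\|g\|_q$ for all $g$ supported in $\Omega_\sigma(\phi)\cap T(\B_1)$. Put
$$
N^*:=\sup_T|T|^{-\mu}N(T).
$$
Since the identity is admissible, it suffices to prove that $N^*\lesssim\sigma^{-1/(qd)}$.

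We begin with a crude bound. For $g$ as above, Proposition~\ref{P:L2} and H\"older's inequality give
$$
\|\E_\phi g\|_q\leq\|\E_\phi g\|_{q_0}^{\frac{q_0}q}\|\E_\phi g\|_\infty^{1-\frac{q_0}q}\lesssim\sigma^{-1}\|g\|_2^{\frac{q_0}q}\|g\|_1^{1-\frac{q_0}q}\lesssim\sigma^{-1}|T|^\kappa\|g\|_q.
$$
Therefore $|T|^{-\mu}N(T)\lesssim\sigma^{-1}|T|^\eta$. In particular $N^*<\infty$, and
\begin{equation}\label{E:small}
|T|^{-\mu}N(T)\lesssim1\quad\text{if }|T|\leq\sigma^{1/\eta}.
\end{equation}

Now suppose that $|T|>\sigma^{1/\eta}$ and that $T(\B_1)$ meets $\Omega_\sigma(\phi)$. Let $\ell$ be the first order Taylor polynomial of $P\circ T$ at $0$, and let $h:=\|P\circ T-\ell\|_*$. Since $H_P\geq\sigma/2$ on $\Omega_\sigma(\phi)$, we have
$$
h^d\geq\tfrac12|T|^2\sigma\geq\tfrac12\sigma^L,\qquad\text{and so}\qquad h\geq\tfrac12\sigma^L.
$$
With the notation \eqref{E:tilde}, it follows that $\tilde\sigma\leq2$, and that $\tilde\phi$ is within $2c$ of the normalized polynomial $h^{-1}(P\circ T-\ell)$. We take $c\leq\tau_0/2$ and apply Proposition~\ref{P:step} to $\tilde\phi$.

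Let $g$ be supported in $\Omega_\sigma(\phi)\cap T(\B_1)$, and let $g_j:=g1_{T(S_j)}$. By \eqref{E:nondeg}, the bound $\tilde\sigma\leq2$, and \eqref{E:scaling2},
$$
\|\E_\phi g_0\|_q\lesssim|T|^\kappa\sigma^{-\frac1{qd}}\|g\|_q\leq|T|^\mu\sigma^{-\frac1{qd}}\|g\|_q.
$$
For $j\geq1$, the function $g_j$ is supported in $\Omega_\sigma(\phi)\cap TT_j(\B_1)$, so
$$
\|\E_\phi g_j\|_q\leq N^*|T|^\mu|T_j|^\mu\|g_j\|_q.
$$
The factor in \eqref{E:scaling} is the same for every $j$. Hence \eqref{E:step} yields
$$
\Bigl\|\sum_{j\geq1}\E_\phi g_j\Bigr\|_q\leq\tfrac12N^*|T|^\mu\|g\|_q.
$$
Combining these estimates with \eqref{E:small}, we find that $N^*\leq C\sigma^{-1/(qd)}+\frac12N^*$. Since $N^*$ is finite, the proof is complete.
\end{proof}

\subsection*{Remarks}
Running this argument with $L^2$ densities for $q$ near $q_0$ would require a version of \eqref{E:step} with an $\ell^2$ sum and almost no loss. The varieties that arise may have principal curvatures of both signs, and for these, $\ell^2$ decoupling into a fixed family of caps loses a power \cite{BD}. The example in the introduction shows that the kernel bound \eqref{E:K1} cannot be improved either. Neither of our arguments, therefore, reaches the affine Tomas--Stein inequality.

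\section{Proof of the optimality result: Proposition~\ref{P:optimality}}\label{S:optimality}

We use a many-variable form of the oscillating curve of \cite{Sjolin}. Constants in this section are independent of $j$. Let $\zeta$ be smooth, supported in $\B_1$, and equal to $1$ on $\B_{1/2}$. With $N_j:=2^{j^2}$, define
$$
\phi(\xi):=\sum_{j\geq2}e^{-N_j}\zeta\bigl(2^{j+3}(\xi-2^{-j}e_1)\bigr)\sum_{i=1}^d\cos(N_j\xi_i).
$$
The summands have disjoint supports, and their $C^k$ norms are summable for each $k$, so $\phi\in C^\infty(\R^d)$. Let $a=1$ on $\B_1$.

Let $G_j$ be the set of $\xi\in B(2^{-j}e_1,2^{-j-4})$ with $|\cos(N_j\xi_i)|\geq\frac12$ for every $i$. For large $j$ we have $|G_j|\gtrsim2^{-jd}$, and $H_\phi\gtrsim(e^{-N_j}N_j^2)^d$ on $G_j$. If $|x|\leq\frac12$ and $|t|\leq e^{N_j}/(2d)$, then $|x\cdot\xi+t\phi(\xi)|\leq1$ on $G_j$. Since $e^{-N_j}N_j^2\leq1$ and $d\beta\leq\frac1q$,
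$$
\|\E_\phi(H_\phi^\beta a1_{G_j})\|_q\gtrsim2^{-jd}(e^{-N_j}N_j^2)^{1/q}e^{N_j/q}=2^{-jd}N_j^{2/q}.
$$
The right side tends to infinity, while $\|1_{G_j}\|_s\leq1$. \qed

\section{Proof of the main theorems: Theorems~\ref{T:main}, \ref{T:L2}, and~\ref{T:poly}}\label{S:main}

Constants in this section may depend on all of the exponents. In the smooth case they may also depend on $\phi$ and $a$, and in the polynomial case on $D$. They never depend on $\sigma$ or $g$.

We first remove the polynomial hypothesis by the localization used in \cite[Section~6]{BS}.

\begin{lemma}\label{L:smooth}
Let $\phi$ be smooth, let $0<\sigma\leq1$, and let $g$ be supported in $\supp a\cap\{H_\phi\geq\sigma\}$. For every $\eps>0$,
\begin{align}
\|\E_\phi g\|_{q_0}&\lesssim\sigma^{-\frac1{d+2}-\eps}\|g\|_2,\label{E:sm1}\\
\|\E_\phi g\|_p&\lesssim\sigma^{-\frac1{pd}-\eps}\|g\|_p,\qquad q_0<p\leq\tfrac{2(d+1)}{d-1}.\label{E:sm2}
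\end{align}
\end{lemma}

\begin{proof}
Take $L=2$ for \eqref{E:sm1}, and $L=L(d,p)$ for \eqref{E:sm2}. Given $\delta>0$, choose an integer $D\geq2dL+L/\delta$. Cover $\supp a$ by $O(r^{-d})$ balls centered in $\supp a$, of radius $r:=c_*\sigma^\delta$, where $c_*$ is small.

For such a ball $B(\xi_0,r)$, let $\tilde\phi(\xi):=h^{-1}\phi(\xi_0+r\xi)$, and let $P$ be the Taylor polynomial of $\tilde\phi$ of degree $D$ at $0$. We choose $h\geq1$, depending only on $\phi,a,D$, so that $\|P\|_*\leq1$. Here $\tilde\sigma=h^{-d}r^{2d}\sigma\leq1$, and
$$
\|\tilde\phi-P\|_*\lesssim r^{D+1}\leq r\cdot r^{2dL}\sigma^L\lesssim c_*\tilde\sigma^L.
$$
For $c_*$ sufficiently small, Proposition~\ref{P:L2} or Proposition~\ref{P:Lq} therefore applies to $\tilde\phi$ and $\tilde\sigma$. We undo the scaling by \eqref{E:scaling} and sum over the balls. These two steps cost a factor $Cr^{-C_d}$, where $C_d$ depends only on $d$. The lemma follows on taking $\delta$ small.
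\end{proof}

Next we move to the other exponents. Given $(s,q)\in\scriptR$, choose $p>q_0$ so close to $q_0$ that
$$
p\leq\min\{q,\tfrac{2(d+1)}{d-1}\},\qquad (p-1)s'\leq q.
$$
Interpolating an $L^p\to L^p$ bound $M$ with the trivial $L^1\to L^\infty$ bound gives an $L^{s_1}\to L^q$ bound $M^{p/q}$, where $s_1'=\frac q{p-1}\geq s'$. Thus $s_1\leq s$, and since $g$ has bounded support, \eqref{E:sm2} implies that
\begin{equation}\label{E:level}
\|\E_\phi g\|_q\lesssim\sigma^{-\frac1{qd}-\eps}\|g\|_s,\qquad (s,q)\in\scriptR.
\end{equation}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:L2}]
Split $g$ according to the sets $\{H_\phi\geq1\}$ and $\{2^{-n}\leq H_\phi<2^{1-n}\}$, $n\geq1$. By \eqref{E:level}, the $n$-th piece contributes $O(2^{-n(\beta-\frac1{qd}-\eps)}\|g\|_s)$ to the left side of \eqref{E:main}. These bounds are summable for small $\eps$. This proves Theorem~\ref{T:main}, and also Theorem~\ref{T:L2} for $q>2+\frac8d$.

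The quantity $b(q):=\frac{d+6}{2qd}-\frac14$ is an affine function of $\frac1q$. It equals $\frac1{d+2}$ at $q=q_0$, and $\frac1{qd}$ at $q=2+\frac8d$. Interpolate \eqref{E:sm1} with \eqref{E:level}, taking in the latter $s=2$ and an exponent slightly larger than $2+\frac8d$. We obtain
$$
\|\E_\phi g\|_q\lesssim\sigma^{-b(q)-\eps}\|g\|_2,\qquad q_0\leq q\leq2+\tfrac8d,
$$
for every $\eps>0$, and we sum as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:poly}]
By Proposition~\ref{P:scaling} with $T$ the identity, Proposition~\ref{P:Lq} applies to every $P\in\scriptP_D$ and every $\sigma>0$. Indeed, we may assume that $\Omega_\sigma(P)\neq\emptyset$, and after we normalize $P$ we then have $\tilde\sigma\leq1$. The interpolation above gives \eqref{E:level} for $\phi=P$, with $\eps=0$.

Since $(q,q)\in\scriptR$, we may assume by H\"older's inequality that $s\leq q$. Choose $q_-<q<q_+$ with $(s,q_\pm)\in\scriptR$. Let $G_n:=\B_1\cap\{2^n\leq H_P<2^{n+1}\}$ for $n\in\mathbb Z$. Then
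$$
\Bigl\|\sum_n\E_P(1_{G_n}g_n)\Bigr\|_{q_\pm}\lesssim\sum_n2^{-\frac n{q_\pm d}}\|g_n\|_s.
$$
The two weights are different powers of $2^n$. Real interpolation of weighted sequence spaces \cite[Theorem~5.6.1]{BL} therefore gives
$$
\Bigl\|\sum_n\E_P(1_{G_n}g_n)\Bigr\|_q\lesssim\Bigl(\sum_n2^{-\frac nd}\|g_n\|_s^q\Bigr)^{1/q}.
$$
Take $g_n=1_{G_n}H_P^{1/(qd)}g$, and use $\ell^s\subseteq\ell^q$.
\end{proof}

\section{Appendix: The proof of Proposition~\ref{P:step}}

We keep the exponent $q$ and the notation \eqref{E:exponents}. Compact sets $\Theta_j\subseteq\R^n$ are said to \emph{decouple with constant $M$} if
$$
\Bigl\|\sum_jf_j\Bigr\|_q\leq M\Bigl(\sum_j\|f_j\|_q^q\Bigr)^{1/q}
$$
whenever $f_j\in L^q(\R^n)$ has Fourier support in $\Theta_j$. By Fubini's theorem, this property passes to compact subsets of the preimages of the $\Theta_j$ under an affine surjection. We use the following form of the $\ell^q$ decoupling theorem of Bourgain--Demeter \cite{BD}.

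\begin{theorem}[\cite{BD}]\label{T:BD}
Let $S$ be a nonsingular symmetric $r\times r$ matrix, let $2\leq q\leq\frac{2(r+2)}r$, and let $C_0\geq1$. Partition $[-\frac12,\frac12]^r$ into $K^r$ cubes $R$ of side $K^{-1}$. Then the sets
$$
\{(z,\omega):\dist(z,R)\leq C_0K^{-1},\ |\omega-\tfrac12\langle Sz,z\rangle|\leq C_0K^{-2}\}
$$
decouple with constant $C(S,C_0,\eps)K^{r(\frac12-\frac1q)+\eps}$, for every $\eps>0$.
\end{theorem}

Our upper bound on $q$ makes the theorem available for all $1\leq r\leq d-1$.

By John's theorem, there exists $c_d>0$ with the following property. Any convex body in $\R^d$ of diameter at most $c_d$, and at distance at most $c_d$ from $\B_1$, is contained in $T(\B_1)$ for some admissible $T$ with $|T|$ comparable to its volume.

The next lemma is proved by the iteration that Pramanik--Seeger \cite{PS} used for cones.

\begin{lemma}\label{L:rank}
Let $\psi$ be smooth near $y_0\in\R^m$, and suppose that $D^2\psi$ has constant rank $r\leq d-1$. There exists a compact neighborhood $W$ of $y_0$ such that, for a sequence of values $\rho\to0$, $W$ is a finite union of compact sets $W_j$ with the following properties.\\
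(i) The sets $\Theta_j:=\{(y,\omega):y\in W_j,\ |\omega-\psi(y)|\leq\rho^2\}$ decouple with constant $\rho^{-r(\mu-\eta)}$.\\
(ii) The sets $W_j$ and $\Theta_j$ lie in convex bodies of diameter at most $c_d$, and of volumes $O(\rho^r)$ and $O(\rho^{r+2})$, respectively.
\end{lemma}

\begin{proof}
Implicit constants here depend only on $\psi$, $y_0$, and $d$. If $r=0$, then $\psi$ is affine and one piece suffices. Let $r\geq1$. We may assume that $y_0=0$, that $y=(y',y'')\in\R^r\times\R^{m-r}$, and that $S:=\partial_{y'}^2\psi(0)$ is nonsingular.

We recall why the level sets of $\nabla\psi$ are flat. With $p:=\partial_{y'}\psi$, the pair $(p,y'')$ is a local coordinate system. By the rank hypothesis, $\partial_{y''}\psi$ is a function of $p$ alone. In these coordinates, the function $\psi^*:=\psi-p\cdot y'$ satisfies $\partial_{y''}\psi^*=\partial_{y''}\psi$ and $\partial_p\psi^*=-y'$. Hence $\psi^*$ is affine in $y''$ for fixed $p$, and so is $y'$. It follows that there is a local diffeomorphism
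$$
Y(u,v)=(u+A(u)v,\,v),
$$
with $A$ a smooth matrix function, such that $\nabla\psi(Y(u,v))$ is independent of $v$.

Let $K$ be a large integer, and let $w:=K^{-2}$. For a cube $Q\subseteq Q_0:=[-\frac w2,\frac w2]^r$ with center $u_Q$ and side $l$, set
$$
W_Q:=Y(Q\times\{|v|\leq w\}),\qquad z_Q(y):=y'-u_Q-A(u_Q)y''.
$$
Let $\lambda_Q$ be the first order Taylor polynomial of $\psi$ at $(u_Q,0)$. It is also the first order Taylor polynomial of $\psi$ at each point $Y(u_Q,v)$. Expanding about that point, we see that for $y=Y(u,v)\in W_Q$,
\begin{equation}\label{E:approx}
z_Q(y)=u-u_Q+O(wl),\qquad \psi(y)=\lambda_Q(y)+\tfrac12\langle Sz_Q(y),z_Q(y)\rangle+O(wl^2).
\end{equation}

Divide $Q$ into $K^r$ equal cubes $Q'$. Let $\rho\leq l/K$, and let $\Theta_{Q'}$ be the vertical $\rho^2$-neighborhood of the graph of $\psi$ over $W_{Q'}$. By \eqref{E:approx}, the affine surjection
$$
(y,\omega)\mapsto\bigl(l^{-1}z_Q(y),\,l^{-2}(\omega-\lambda_Q(y))\bigr)
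$$
carries the $\Theta_{Q'}$ into the sets of Theorem~\ref{T:BD}, with $C_0$ independent of $K$ and $Q$. We fix $K$ so large that the resulting decoupling constant is at most
$$
K^{r(\frac12-\frac1q+\eta)}=K^{r(\mu-\eta)}.
$$
Start from $W:=W_{Q_0}$ and apply this step $n$ times. This gives (i) with $\rho=wK^{-n}$, the $W_j$ being the sets $W_Q$ with $Q$ of side $\rho$.

For these $Q$, \eqref{E:approx} shows that $W_Q$ lies in $\{|z_Q|\leq C\rho,\ |y''|\leq w\}$, and that $|\omega-\lambda_Q(y)|\lesssim\rho^2$ on $\Theta_Q$. The convex bodies defined by these inequalities have diameter $O(w)$. This gives (ii) if $K$ is large.
\end{proof}

Fix a normalized polynomial $P_0$. A \emph{$\gamma$-cover} of a compact set $Z\subseteq\B_1$ consists of a number $\tau>0$, finitely many admissible maps $T_j$, and compact sets $N_j\subseteq T_j(\B_1)$, subject to two conditions. First, $\bigcup N_j$ contains a neighborhood of $Z$. Second,
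$$
\Bigl\|\sum_jf_j\Bigr\|_q\leq\gamma\Bigl(\sum_j|T_j|^{-\mu q}\|f_j\|_q^q\Bigr)^{1/q}
$$
whenever $f_j\in L^q(\R^{d+1})$ has Fourier support in $\{(\xi,\omega):\xi\in N_j,\ |\omega-P_0(\xi)|\leq\tau\}$. We say that $Z$ is \emph{negligible} if it has a $\gamma$-cover for every $\gamma>0$.

\begin{lemma}\label{L:glue}
Let $Z'\subseteq Z\subseteq\B_1$ be compact. Suppose that $Z'$ is negligible, and that each point of $Z\setminus Z'$ has a negligible compact neighborhood in $Z$. Then $Z$ is negligible.
\end{lemma}

\begin{proof}
By the triangle inequality, a $\gamma_1$-cover of $Z_1$ and a $\gamma_2$-cover of $Z_2$ together form a $(\gamma_1+\gamma_2)$-cover of $Z_1\cup Z_2$, with the smaller value of $\tau$. In particular, finite unions of negligible sets are negligible.

Take a $\frac\gamma2$-cover of $Z'$, and remove from $Z$ the interior of $\bigcup N_j$. What remains is a compact subset of $Z\setminus Z'$. It is contained in finitely many negligible sets, and so it also has a $\frac\gamma2$-cover.
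\end{proof}

\begin{lemma}\label{L:semialg}
Every compact semialgebraic set $Z\subseteq\B_1$ of dimension less than $d$ is negligible.
\end{lemma}

\begin{proof}
We induct on $m:=\dim Z$, the empty set being negligible. We use standard facts from semialgebraic geometry \cite[Chapters~2 and~9]{BCR}.

Off a closed semialgebraic subset of smaller dimension, $Z$ is an $m$-dimensional analytic manifold. This manifold is covered by the finitely many relatively open semialgebraic sets on which the projection to some $m$ of the coordinates is a local diffeomorphism. On each of these sets, choose one of the remaining coordinates, and regard it locally as a function $\psi$ of those $m$. The rank of $D^2\psi$ is a semialgebraic function, so it is locally constant off a set of dimension less than $m$. Let $Z'$ be the closure of the union of all of these exceptional sets. Then $Z'$ is negligible by induction.

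Near a point of $Z\setminus Z'$, after permuting coordinates, $Z$ is thus contained in a graph $\xi_d=\psi(\xi_1,\ldots,\xi_{d-1})$, where $D^2\psi$ has constant rank $r\leq d-1$. We apply Lemma~\ref{L:rank} and take $N_j:=\Theta_j\subseteq\R^d$ and $\tau=1$. The admissible maps may be chosen with $|T_j|\lesssim\rho^{r+2}$. For each $\rho$, we obtain a $\gamma$-cover of one fixed compact neighborhood of the point in $Z$, with
$$
\gamma\lesssim\rho^{-r(\mu-\eta)}\rho^{(r+2)\mu}=\rho^{r\eta+2\mu}.
$$
This tends to $0$ with $\rho$, and Lemma~\ref{L:glue} closes the induction.
\end{proof}

\begin{lemma}\label{L:zero}
The set $Z_0:=\B_1\cap\{H_{P_0}=0\}$ is negligible.
\end{lemma}

\begin{proof}
If $H_{P_0}\not\equiv0$, this follows from Lemma~\ref{L:semialg}. Otherwise $Z_0=\B_1$, and since $P_0$ is not affine, the maximal rank $r$ of $D^2P_0$ satisfies $1\leq r\leq d-1$. The subset $Z'$ of $\B_1$ on which the rank is smaller than $r$ is negligible, by Lemma~\ref{L:semialg}.

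Near any other point, we apply Lemma~\ref{L:rank} to $\psi=P_0$, and take $N_j:=W_j$ and $\tau=\rho^2$. Now $|T_j|\lesssim\rho^r$, so we obtain $\gamma$-covers of a fixed neighborhood, with
$$
\gamma\lesssim\rho^{-r(\mu-\eta)}\rho^{r\mu}=\rho^{r\eta}.
$$
Since $r\geq1$, this tends to $0$ with $\rho$, and Lemma~\ref{L:glue} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:step}]
For a normalized $P_0$, take a $\frac12$-cover of $Z_0$, and let
$$
S_j:=(\B_1\cap N_j)\setminus\bigcup_{i<j}N_i,\qquad S_0:=\B_1\setminus\bigcup_jN_j.
$$
The closure of $S_0$ misses $Z_0$, so $H_{P_0}\geq2c(P_0)$ on $S_0$ for some $c(P_0)\in(0,1]$. Choose $\tau(P_0)\in(0,1]$, no larger than the number $\tau$ in the cover, such that $\|\phi-P_0\|_*\leq\tau(P_0)$ implies $H_\phi\geq c(P_0)$ on $S_0$. For such $\phi$, the Fourier transform of $\E_\phi g_j$ is supported on the graph of $\phi$ over $N_j$, and so \eqref{E:step} holds.

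The normalized polynomials form a compact subset of $\scriptP_D$. Cover this set by finitely many of the open balls with center $P_0$ and radius $\tau(P_0)/2$. The proposition follows, with $\tau_0$ the least of these radii and $c_0$ the least of the corresponding numbers $c(P_0)$.
\end{proof}

\end{document}
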